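\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ep}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{no}[thm]{Notation}

\begin{document}

\title{Morse Theory on Real Loci and the Paulsen Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
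Ho and Liu \cite{HL} obtained the Morse indices of the Yang-Mills functional on
the fixed locus of an anti-holomorphic involution from a complex dimension
count. We give an analogous quantitative count for real and complex frames. We
solve the Paulsen problem for arbitrary prescribed norms, with a bound of
optimal order. For squared norms bounded away from one, our count gives
dimension-free bounds of optimal order in the operator norm and for each
individual vector.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\bF$ be $\bR$ or $\bC$. Vectors $v_1,\ldots,v_n\in\bF^d$ form a
{\em Parseval frame} if $\sum v_iv_i^*=I$. By the Schur-Horn theorem
\cite{Horn}, there is a Parseval frame with $|v_i|^2=c_i$ exactly when
$0\leq c_i\leq 1$ and $\sum c_i=d$. Suppose that $u_1,\ldots,u_n$ satisfy
these equations approximately:
\begin{equation}\label{eqn:nearly}
(1-\ep)I\leq \sum_{i=1}^n u_iu_i^*\leq (1+\ep)I,\qquad
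(1-\ep)c_i\leq |u_i|^2\leq (1+\ep)c_i .
\end{equation}
The {\em Paulsen problem} asks how small $\sum|u_i-v_i|^2$ can be made by an
exact solution $(v_i)$ in the equal norm case $c_i=d/n$. Cahill and Casazza
\cite{CC} showed that it is equivalent to a problem about diagonals of
projections. They also posed it for arbitrary norms, and with an arbitrary
frame operator in place of $I$.

For equal norms, the first bounds \cite{BC,CFM} depended on $n$ and were
polynomial when $n$ and $d$ are coprime. Kwok, Lau, Lee and Ramachandran
\cite{KLLR} proved the bound $O(\ep d^{13/2})$, and Hamilton and Moitra
\cite{HM} improved it to $O(\ep d^2)$. No general bound can be of smaller order
than $\ep d$ (see \cite{CC,KLLR}). Ramachandran \cite{Ra} reached this order in
wide ranges of the parameters, and we understand that Lau and Ramachandran have
announced it for all equal norm frames. For diagonals of general self-adjoint
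matrices, Chen and Li \cite{CL} proved a perturbation theorem with exponent
$1/2$, whose constant depends on the matrix.

The equation $\sum v_iv_i^*=I$ is a moment map equation, as is the flatness of a
connection on a Riemann surface. Atiyah and Bott \cite{AB} studied the latter
through the Morse theory of the Yang-Mills functional. Ho and Liu \cite{HL}
treated a nonorientable surface by realizing its connections as the fixed locus
of an anti-holomorphic, anti-symplectic involution. The real index of a critical
point on the fixed locus equals the complex index upstairs, which is an Euler
characteristic. When the surface is hyperbolic, this number is at least two away
from the absolute minimum, so the other critical points can be avoided. They
deduced that the space of flat connections on each bundle is connected.

Here we use second variations, including an index count analogous to theirs,
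to bound distances. Real frames are the fixed locus of
complex conjugation on complex frames. We minimize a functional which measures
both the error in the moment map equation and the distance to the given frame.
A minimizer is an approximate critical point of one component of the moment map.
We show that the index count survives the approximation, so that a minimizer
cannot have a large error. Our results are the following. They hold over $\bR$
and $\bC$, and $C$ denotes an absolute constant.
\begin{enumerate}
\item Let $A$ be a self-adjoint matrix with $k$ distinct eigenvalues, lying in
an interval of length $w$. If $c$ is majorized by the eigenvalues of $A$, there
is a matrix $B$ with the same eigenvalues and with diagonal $c$ such that
$$
\Tr(A-B)^2\leq Ck^3w\sum_i|A_{ii}-c_i| .
$$
(Theorem \ref{thm:SH})
\item Every Parseval frame $(u_i)$ is within squared distance
$C\sum_i\bigl||u_i|^2-c_i\bigr|$ of a Parseval frame with squared norms $c_i$,
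whenever such frames exist. Hence \eqref{eqn:nearly} gives the optimal bound
$C\ep d$ for all $(c_i)$. For a general frame operator the first bound holds with
a constant depending only on its set of eigenvalues. (Section \ref{sec:paulsen})
\item Suppose that $c_i\leq 1-\kappa$ for all $i$. Then the exact solution can
be chosen so that
$$
\sum_i(u_i-v_i)(u_i-v_i)^*\leq C\kappa^{-3}\ep I,\qquad
|u_i-v_i|^2\leq C\kappa^{-4}\ep\, c_i\quad\textup{for every }i.
$$
This covers all equal norm frames with $n\geq 2d$, with $\kappa=1/2$. The
dependence on $\kappa$ cannot be removed. (Theorem \ref{thm:op})
\end{enumerate}
We claim no priority for the equal norm case of the bound $C\ep d$. To our
knowledge (1), (2) in this generality, and (3) are new. Each inequality in (3)
implies a bound of order $\ep d$, the first by taking the trace and the second by
summing over $i$, so (3) strengthens that bound even for equal norms. We do not
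know whether the factor $k^3$ in (1) is needed.

Several ingredients come from other work. The Morse theory of the norm square of
a moment map is due to Kirwan \cite{Ki}, and real loci of torus actions were
studied by Duistermaat \cite{Du}. The symplectic description of frames is
developed in \cite{NS}. Benedetto and Fickus \cite{BF} showed by a second
variation that the frame potential has no local minima other than the global
ones. Perturbations which preserve the equations to first order are used in
\cite{KLLR,Ra}, followed there by a scaling flow. The barrier function in Section
\ref{sec:op} is that of \cite{BSS}, in the regularized form of \cite{ALO}; its
second order expansion is used for discrepancy problems in \cite{PV}.

The paper is arranged as follows. Section \ref{sec:frames} fixes notation and
relates frames to their Gram matrices. Section \ref{sec:index} describes the
Yang-Mills functional on frames and the involution, and proves the index
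inequality at approximate critical points. In Section \ref{sec:SH} we treat the
moment map of the diagonal torus, where a single negative direction suffices,
and prove (1) and (2). In Section \ref{sec:op} we treat the moment map of $U(d)$,
where we need the whole negative space. There we prove (3) and give examples.

\section{Frames and Gram Matrices}\label{sec:frames}

\subsection{Admissible diagonals}

\begin{no}
We write $\|X\|$, $\|X\|_2$ and $\|X\|_1$ for the operator, Hilbert-Schmidt and
trace norms of a linear map $X$. For $x\in\bR^n$, let $\|x\|_1=\sum|x_i|$. The
positive and negative parts of a real number or self-adjoint operator are
$X_+$ and $X_-$, so that $X=X_+-X_-$. Scalars are identified with scalar
matrices. The standard basis vectors are $e_i$. The letter $C$ stands for an
absolute constant, which may change from one occurrence to the next.
\end{no}

Given a self-adjoint $n\times n$ matrix $A$ over $\bF$, let $\cO(A)$ be its orbit
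under conjugation by $O(n)$ if $\bF=\bR$, and by $U(n)$ if $\bF=\bC$. We call
$c\in\bR^n$ {\em admissible} for $A$ if it is majorized by the eigenvalues of
$A$, that is,
\begin{equation}\label{eqn:major}
\sum_i c_i=\Tr A,\qquad \sum_i(t-c_i)_+\leq \Tr(t-A)_+\quad\textup{for all }t\in\bR.
\end{equation}
If $A$ is a projection of rank $d$, this says that $0\leq c_i\leq1$ and
$\sum c_i=d$.

\subsection{From Gram matrices to frames}
We identify $u_1,\ldots,u_n\in\bF^d$ with the $d\times n$ matrix $U$ having these
columns. Its {\em frame operator} is $UU^*=\sum u_iu_i^*$. Its {\em Gram matrix}
$U^*U$ has diagonal entries $|u_i|^2$.

\begin{lm}\label{thm:lift}
Suppose that $S=UU^*$ is invertible. Let $g$ be the least distance between two
distinct points of $\operatorname{spec}(S)\cup\{0\}$, and let $A=U^*U$. For every
$B\in\cO(A)$ there is a $d\times n$ matrix $V$ over $\bF$ such that
$$
VV^*=S,\qquad V^*V=B,\qquad \|U-V\|_2^2\leq 2\|S\|g^{-2}\|A-B\|_2^2 .
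$$
\end{lm}
\begin{proof}
Let $Q_\alpha$ and $Q'_\alpha$ be the spectral projections of $A$ and $B$.
Decomposing $\bF^d$ into eigenspaces of $S$, we write
$U=(\sqrt{\alpha}\,W_\alpha)_{\alpha>0}$, where $W_\alpha W_\alpha^*=I$ and
$W_\alpha^*W_\alpha=Q_\alpha$. By polar decomposition, there is $Z_\alpha$ with
$Z_\alpha Z_\alpha^*=I$, $Z_\alpha^*Z_\alpha=Q'_\alpha$ and
$Z_\alpha W_\alpha^*\geq 0$. If $t_j\in[0,1]$ are the eigenvalues of
$Z_\alpha W_\alpha^*$, then
$$
\|W_\alpha-Z_\alpha\|_2^2=2\sum_j(1-t_j)\leq 2\sum_j(1-t_j^2)
=2\sum_{\alpha'\neq\alpha}\Tr(Q_\alpha Q'_{\alpha'}).
$$
Since $\|A-B\|_2^2=\sum_{\alpha,\alpha'}(\alpha-\alpha')^2\Tr(Q_\alpha Q'_{\alpha'})$,
we may take $V=(\sqrt{\alpha}\,Z_\alpha)_{\alpha>0}$.
\end{proof}

\section{The Yang-Mills Functional and Its Morse Index}\label{sec:index}

\subsection{Involution on the space of frames}
Fix positive weights $c_1,\ldots,c_n$. We view a point of $(\CP^{d-1})^n$ as a
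list $P=(P_i)$ of projections $P_i=v_iv_i^*$, where now $|v_i|=1$. Up to
normalization, the moment map of the action of $U(d)$ is
$$
\mu(P)=\sum_i c_iP_i .
$$
The analogue of the Yang-Mills functional is $L(P)=\|\mu(P)-I\|_2^2$. Complex
conjugation is an anti-holomorphic, anti-symplectic involution $\tau$ which
preserves $L$. Its fixed locus is $(\RP^{d-1})^n$.

The tangent space at $P$ is $H=\bigoplus_i v_i^\perp$, which we give the norm
$|y|^2=\sum|y_i|^2$. For $y\in H$, let $P_i(t)$ be the projection onto
$v_i+ty_i$. Then
\begin{equation}\label{eqn:curve}
P_i(t)=P_i+t(y_iv_i^*+v_iy_i^*)+t^2(y_iy_i^*-|y_i|^2P_i)+O(t^3).
\end{equation}
The derivative of $\mu$ along this curve is $Dy+(Dy)^*$, where
$$
D:H\to M_d(\bC),\qquad Dy=\sum_i c_iy_iv_i^*
$$
is complex linear. We give $M_d(\bC)$ the Hilbert-Schmidt norm.

For a self-adjoint $d\times d$ matrix $s$, define
$$
s_i=v_i^*sv_i,\qquad r_i=(s-s_i)v_i\in v_i^\perp .
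$$
The point $P$ is critical for the function $\Tr(s\mu)$ if and only if all $r_i$
vanish. The coefficient of $t^2$ in $\Tr(s\mu(P(t)))$ is
\begin{equation}\label{eqn:q}
q_s(y)=\sum_i c_i\,y_i^*(s-s_i)y_i .
\end{equation}

\subsection{The index at a critical point}
This subsection explains the estimate that follows it. Let $P$ be a critical
point of $L$, and let $s=\mu(P)-I$. Then each $v_i$ is an eigenvector of $s$. List
the eigenspaces of $s$ by decreasing eigenvalue. Suppose that the $a$-th has
dimension $d_a$ and contains $n_a$ of the vectors. The negative space of $q_s$
has complex dimension $\sum_{a<b}n_ad_b$. The map $D$ sends it to the negative
space of $\ad s$, of complex dimension $\sum_{a<b}d_ad_b$. On the kernel, the
Hessian of $L$ is negative definite. So the complex index is at least the Euler
characteristic
\begin{equation}\label{eqn:euler}
\sum_{a<b}n_ad_b-\sum_{a<b}d_ad_b .
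\end{equation}
If $P$ is real, these spaces are $\tau$-invariant, and \eqref{eqn:euler} is also
a lower bound for the real index on the fixed locus. This is the counterpart for
frames of the index computation in \cite[Section 5]{HL}.

\subsection{The index at an approximate critical point}
When the $r_i$ are small but not zero, we replace dimensions by traces. If
$\nu_1,\ldots,\nu_d$ are the eigenvalues of $s$, let
$$
\beta(s)=\Tr(\ad s)_-=\sum_{j,l}(\nu_j-\nu_l)_+ .
$$
We say that a finite family $(x^\alpha)$ in a Hermitian space has {\em bound} $b$
if $\sum_\alpha|\langle x^\alpha,x\rangle|^2\leq b|x|^2$ for all $x$.

\begin{pro}\label{thm:index}
Let $0<\kappa<1$. Suppose that $c_i\leq1-\kappa$ for all $i$ and that
$\mu(P)\geq(1-\zeta)I$. Let $R$ be the matrix with columns $c_ir_i$, and suppose
that
\begin{equation}\label{eqn:omega}
\|R\|_1\leq\omega,\qquad \Bigl\|\sum_i c_ir_iv_i^*\Bigr\|_1\leq\omega,\qquad
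\sum_i c_i|r_i|\leq d\omega .
\end{equation}
For every $\eta>0$ there is a family $(y^\alpha)$ in $H$ with bound $1$, such
that $(Dy^\alpha)$ has bound $\eta^2$ and
$$
\sum_\alpha q_s(y^\alpha)\leq-(\kappa-\zeta)\beta(s)+2d\omega+d\omega/\eta .
$$
If $s$ and the $v_i$ are real, the $y^\alpha$ can be taken real.
\end{pro}
\begin{proof}
Let $\cA_i$ be the compression of $s-s_i$ to $v_i^\perp$. Let
$\cA=\bigoplus\cA_i$ and $\cC=\bigoplus c_i$. These operators on $H$ commute,
and $q_s(y)=\langle\cC\cA y,y\rangle$.

\noindent
{\bf 1.} Claim: $\Tr(\cC\cA_-)\geq(1-\zeta)\beta(s)-2d\omega$.

Let $\phi(t)=\sum_l(t-\nu_l)_+$. This function is nonnegative and convex, its
right derivative $\phi'$ takes values in $[0,d]$, and $\Tr\phi(s)=\beta(s)$. We
have
$$
s-s_i=(\cA_i\oplus0)+(r_iv_i^*+v_ir_i^*),
$$
and the negative part of the last term has trace $|r_i|$. Since
$X\mapsto\Tr X_-$ is subadditive,
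$$
\Tr(\cA_i)_-\geq\phi(s_i)-|r_i| .
$$
Convexity gives the operator inequality
$\phi(s_i)\geq\phi(s)-\phi'(s)(s-s_i)$. We evaluate it on $v_i$ and sum:
$$
\sum_ic_i\phi(s_i)\geq\Tr(\phi(s)\mu(P))-\Tr\Bigl(\phi'(s)\sum_ic_ir_iv_i^*\Bigr)
\geq(1-\zeta)\beta(s)-d\omega .
$$
The claim follows from the last bound in \eqref{eqn:omega}.

\noindent
{\bf 2.} Claim: $\cK=D\cA-(\ad s)D$ satisfies $\|\cK\|_1\leq2d\omega$.

We have $\cA_iy_i=(s-s_i)y_i-(r_i^*y_i)v_i$ and $v_i^*s=s_iv_i^*+r_i^*$. So
$$
\cK y=\sum_ic_iy_ir_i^*-\sum_ic_i(r_i^*y_i)P_i .
$$
The first sum is the restriction to $H$ of the map $Y\mapsto YR^*$ on
$d\times n$ matrices, whose trace norm is $d\|R\|_1$. The second is a sum of
maps of rank at most one, with norms $c_i|r_i|$.

\noindent
{\bf 3.} Construction of the family.

Let $\chi$ be the projection onto the negative space of $\cA$. Define
$$
D_0=D\chi,\qquad \cG=(\eta^2+D_0D_0^*)^{-1},\qquad
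\cN=D_0^*\cG D_0,\qquad \cS=\chi-\cN .
$$
Then $0\leq\cN\leq\chi$, so $0\leq\cS\leq\chi$. Also
$$
D\cS D^*=\eta^2D_0D_0^*\cG\leq\eta^2,\qquad \|D_0^*\cG\|\leq\frac{1}{2\eta}.
$$
Since $D_0\cA_-=-D\cA\chi=-(\ad s)D_0-\cK\chi$ and $0\leq D_0D_0^*\cG\leq 1$,
Claim 2 gives
$$
\Tr(\cN\cA_-)=-\Tr(D_0D_0^*\cG\ad s)-\Tr(D_0^*\cG\cK\chi)
\leq\beta(s)+d\omega/\eta .
$$
Now $\cC\cA_-\leq(1-\kappa)\cA_-$. Together with Claim 1, this gives
$$
\Tr(\cS\cC\cA)=-\Tr(\cC\cA_-)+\Tr(\cN\cC\cA_-)
\leq-(\kappa-\zeta)\beta(s)+2d\omega+d\omega/\eta .
$$
Let $(y^\alpha)$ be the image under $\cS^{1/2}$ of an orthonormal basis of $H$.
Then $\sum_\alpha y^\alpha(y^\alpha)^*=\cS$, and the three required inequalities
follow.

\noindent
{\bf 4.} The fixed locus.

If $s$ and the $v_i$ are real, all the above operators commute with $\tau$. An
orthonormal basis of the real space $H^\tau$ is an orthonormal basis of the
complex space $H$. With this choice the $y^\alpha$ lie in $H^\tau$, and the
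inequalities are unchanged.
\end{proof}

\section{Prescribed Diagonals and Prescribed Norms}\label{sec:SH}

The map $\diag:\cO(A)\to\bR^n$ is the moment map of the diagonal torus when
$\bF=\bC$, and its restriction to the fixed locus of conjugation when $\bF=\bR$.
Two eigenvectors with different eigenvalues determine a copy of $\CP^1$ in the
complex orbit. If they are real, it meets the fixed locus in a circle. We use
these circles as negative directions over both fields.

\subsection{Halving the error}

\begin{pro}\label{thm:half}
Let $0\leq A\leq I$ have $k$ distinct eigenvalues. Let $c$ be admissible for $A$,
and let $e=\|\diag A-c\|_1>0$. Then there is $B\in\cO(A)$ such that
$$
\|\diag B-c\|_1\leq e/2,\qquad \|B-A\|_2^2\leq(136k)^3e .
$$
\end{pro}
\begin{proof}
Let $\gamma=1/(34k)$ and $\lambda=\gamma^3/64=(136k)^{-3}$. For $B\in\cO(A)$,
define
$$
\Delta=B-A,\qquad x_i=B_{ii}-c_i,\qquad m_i=|\Delta e_i|^2,\qquad
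\eta_i=\lambda m_i+e/n,
$$
$$
f_i=\sqrt{x_i^2+\eta_i^2},\qquad F(B)=\sum_if_i .
$$
The function $F$ is smooth on the compact manifold $\cO(A)$. From now on, $B$ is
a minimizer. We have $\sum\eta_i\leq F(B)\leq F(A)\leq2e$, so
\begin{equation}\label{eqn:budget}
\lambda\|\Delta\|_2^2=\lambda\sum_im_i\leq e .
\end{equation}
It remains to show that $\|x\|_1\leq e/2$.

\noindent
{\bf 1.} The first variation.

Let $s$ and $T$ be the diagonal matrices with entries $s_i=x_i/f_i$ and
$T_i=\eta_i/f_i\in(0,1]$. The differential of $F$ at $B$ is $N\mapsto\Tr(hN)$,
where
$$
h=s+\lambda(T\Delta+\Delta T).
$$
It vanishes on $[Z,B]$ for every skew-adjoint $Z$. So $h$ commutes with $B$. Since
$(h-s_i)e_i=\lambda(T+T_i)\Delta e_i$, we have
\begin{equation}\label{eqn:row}
|(h-s_i)e_i|\leq2\lambda\sqrt{m_i}\qquad\textup{for every }i.
\end{equation}

\noindent
{\bf 2.} Claim: Suppose that $a,b\in\bF^n$ are unit vectors with
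$$
Ba=\alpha a,\quad Bb=\alpha'b,\quad ha=pa,\quad hb=p'b,\quad \alpha>\alpha' .
$$
Then $p-p'<\gamma$.

Suppose that $p-p'\geq\gamma$. Let $g=\alpha-\alpha'\in(0,1]$ and
$w_i=|a_i|^2+|b_i|^2$, so that $\sum w_i=2$. By \eqref{eqn:row}, both
$|p-s_i||a_i|$ and $|p'-s_i||b_i|$ are at most $2\lambda\sqrt{m_i}$. So
$\gamma|a_ib_i|\leq2\lambda\sqrt{m_i}(|a_i|+|b_i|)$, and
\begin{equation}\label{eqn:ab}
|a_ib_i|^2\leq8\lambda^2m_iw_i/\gamma^2 .
\end{equation}
Rotation in the plane of $a$ and $b$ gives a curve in $\cO(A)$,
$$
B(t)=B+tN+t^2g(bb^*-aa^*)+O(t^3),\qquad N=g(ab^*+ba^*).
$$
We have $|Ne_i|^2=g^2w_i$. By \eqref{eqn:ab} and the Cauchy-Schwarz inequality,
the derivatives at $t=0$ satisfy
$$
\dot x_i^2\leq32g^2\lambda^2m_iw_i/\gamma^2,\qquad
\dot\eta_i^2\leq4g^2\lambda^2m_iw_i .
$$
The Hessian of $\sqrt{x^2+\eta^2}$ at $(x_i,\eta_i)$ is at most $1/f_i$ times the
identity, and $f_i\geq\lambda m_i$. So the coefficient of $t^2$ in $F(B(t))$ is at
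most
$$
-g(p-p')+\lambda\sum_iT_i|Ne_i|^2+\sum_i\frac{\dot x_i^2+\dot\eta_i^2}{2f_i}
\leq-g\gamma+g^2\Bigl(6\lambda+\frac{32\lambda}{\gamma^2}\Bigr)<0 .
$$
This contradicts the minimality of $B$.

\noindent
{\bf 3.} Choice of a threshold.

For each eigenvalue $\alpha$ of $B$, let $p_\alpha$ be the largest eigenvalue of
$h$ on $\ker(B-\alpha)$. There are $k$ such numbers, so some
$\theta\in[0,4k\gamma]$ has distance at least $2\gamma$ from all of them. Let
$\alpha_0$ be the largest $\alpha$ with $p_\alpha>\theta$; if there is none, let
it be the smallest eigenvalue of $B$. Let $\Pi^+$ and $\Pi^-$ be the spectral
projections of $B$ for the eigenvalues greater than and less than $\alpha_0$.
Then $h\leq\theta-2\gamma$ on the image of $\Pi^+$. By Claim 2,
$h\geq\theta+\gamma$ on the image of $\Pi^-$.

Let $J=\{i\mid s_i>\theta\}$. By \eqref{eqn:row},
$$
|\Pi^+e_i|^2\leq4\lambda^2m_i/\gamma^2\quad(i\in J),\qquad
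|\Pi^-e_i|^2\leq4\lambda^2m_i/\gamma^2\quad(i\notin J).
$$

\noindent
{\bf 4.} The error.

Let $B^\pm=(B-\alpha_0)_\pm$, so that $0\leq B^\pm\leq\Pi^\pm$. By Step 3 and
\eqref{eqn:budget},
$$
\sum_{i\in J}(B_{ii}-\alpha_0)
=-\Tr B^-+\sum_{i\in J}B^+_{ii}+\sum_{i\notin J}B^-_{ii}
\leq-\Tr B^-+\frac{\gamma e}{16}.
$$
By \eqref{eqn:major},
$$
\sum_{i\in J}(c_i-\alpha_0)\geq-\sum_i(\alpha_0-c_i)_+\geq-\Tr B^- .
$$
Subtracting, we get $\sum_{i\in J}x_i\leq\gamma e/16$. We have $x_i>0$ for
$i\in J$, and $x_i\leq\theta f_i$ for $i\notin J$. Since $\sum x_i=0$,
$$
\|x\|_1=2\sum_i(x_i)_+\leq\frac{\gamma e}{8}+2\theta F(B)
\leq17k\gamma e=\frac{e}{2}. \qedhere
$$
\end{proof}

\subsection{Stability of the Schur-Horn theorem}

\begin{thm}\label{thm:SH}
Let $A$ be a self-adjoint matrix over $\bF$ with $k$ distinct eigenvalues, all in
an interval of length $w$. For every $c$ admissible for $A$ there is
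$B\in\cO(A)$ such that
$$
\diag B=c,\qquad \|A-B\|_2^2\leq12\,(136k)^3\,w\,\|\diag A-c\|_1 .
$$
\end{thm}
\begin{proof}
If $A$ is scalar, then $c=\diag A$. Otherwise, an affine change of $A$ and $c$
reduces us to $0\leq A\leq I$ and $w=1$. Let $e=\|\diag A-c\|_1$. We apply
Proposition \ref{thm:half} repeatedly, stopping if the error vanishes. This gives
$A=A_0,A_1,\ldots$ in $\cO(A)$ with
$$
\|\diag A_j-c\|_1\leq2^{-j}e,\qquad
\|A_{j+1}-A_j\|_2^2\leq(136k)^3\,2^{-j}e .
$$
Let $B$ be the limit. The bound follows from $(1-2^{-1/2})^{-2}<12$.
\end{proof}

\subsection{The Paulsen problem with prescribed norms}\label{sec:paulsen}
If the frame operator has $k$ distinct eigenvalues, the Gram matrix has at most
$k+1$. So Theorem \ref{thm:SH} and Lemma \ref{thm:lift} give the following.

\begin{thm}\label{thm:frames}
Suppose that $S=\sum u_iu_i^*$ is invertible and has $k$ distinct eigenvalues.
Let $g$ be as in Lemma \ref{thm:lift}, and let $c$ be admissible for the Gram
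matrix of $(u_i)$. Then there are $v_1,\ldots,v_n\in\bF^d$ with $\sum v_iv_i^*=S$
and $|v_i|^2=c_i$ such that
$$
\sum_i|u_i-v_i|^2\leq Ck^3\,\frac{\|S\|^2}{g^2}\sum_i\bigl||u_i|^2-c_i\bigr| .
$$
In particular, the constant is absolute when $S=I$.
\end{thm}

\begin{cor}\label{thm:paulsen}
Let $0\leq c_i\leq1$ and $\sum c_i=d$. If $u_1,\ldots,u_n\in\bF^d$ satisfy
\eqref{eqn:nearly} with $\ep\leq1/2$, there is a Parseval frame with
$|v_i|^2=c_i$ and $\sum|u_i-v_i|^2\leq C\ep d$.
\end{cor}
\begin{proof}
The frame $U'=(UU^*)^{-1/2}U$ is Parseval, and $\|U-U'\|_2^2\leq\ep^2d$. Its
squared norms lie between $\frac{1-\ep}{1+\ep}c_i$ and $\frac{1+\ep}{1-\ep}c_i$,
so they differ from $c_i$ by at most $4\ep c_i$. Apply Theorem \ref{thm:frames}
to $U'$.
\end{proof}

\section{The Paulsen Problem in the Operator Norm}\label{sec:op}

Throughout this section, $0<\kappa<1$, $0<c_i\leq1-\kappa$ and $\sum c_i=d$.

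\subsection{Halving the error}
Let
$$
\lambda=2^{-27}\kappa^3,\qquad \Lambda=\frac{20}{\lambda\kappa}.
$$

\begin{pro}\label{thm:ophalf}
Let $P^0=(P^0_i)$ be rank one projections over $\bF$ with
$\|\mu(P^0)-I\|\leq\ep$, where $0<\ep\leq\kappa/20$. Then there are rank one
projections $P=(P_i)$ over $\bF$ such that
$$
\|\mu(P)-I\|\leq\frac{\ep}{2},\qquad
\sum_ic_i(P_i-P_i^0)^2\leq\frac{5\ep}{\lambda}I,\qquad
\|P_i-P_i^0\|^2\leq\Lambda\ep .
$$
\end{pro}
\begin{proof}
{\bf 1.} The functional.

Given $P$, let
$$
\Delta_i=P_i-P_i^0,\qquad M=\sum_ic_i\Delta_i^2,\qquad E=\mu(P)-I .
$$
If $\Delta_i\neq0$, then $\Delta_i^2$ is $\|\Delta_i\|^2$ times the projection
onto the plane spanned by the two lines. Define
$$
X_1=E,\quad X_2=-E,\quad X_3=\lambda M,\qquad
\delta_1=\delta_2=\ep/16,\quad\delta_3=\ep .
$$
Since $\Tr E=0$, the largest eigenvalue of each $X_j$ is nonnegative. Consider
$$
\Phi(P,z)=\sum_{j=1}^3\Bigl(z_j+\frac{\delta_j^2}{d}\Tr(z_j-X_j)^{-1}\Bigr).
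$$
Here $P$ is defined over $\bF$ and satisfies $\|\Delta_i\|^2\leq\Lambda\ep$ for
all $i$, and $z_j$ is greater than the largest eigenvalue of $X_j$. The sublevel
sets of $\Phi$ are compact. From now on, $(P,z)$ is a minimizer.

At $P^0$, we may take $z_j$ to be $\delta_j$ plus the largest eigenvalue of
$X_j$. This shows that $\min\Phi\leq2\ep+2(\delta_1+\delta_2+\delta_3)\leq5\ep$.
Hence
\begin{equation}\label{eqn:apriori}
\|E\|\leq5\ep,\qquad\lambda\|M\|\leq5\ep,\qquad\|\mu(P)\|\leq2 .
\end{equation}
It remains to show that $\|E\|\leq\ep/2$. Suppose that $\|E\|>\ep/2$.

Let $G_j=(z_j-X_j)^{-1}$ and $\rho_j=(\delta_j^2/d)G_j^2$. Differentiating in
$z_j$, and then using the Cauchy-Schwarz inequality, we get
\begin{equation}\label{eqn:rho}
\Tr\rho_j=1,\qquad\Tr G_j\leq d/\delta_j .
\end{equation}
If $z_j$ is fixed and $X_j$ is replaced by $X_j+N$, the $j$-th term of $\Phi$
changes by
\begin{equation}\label{eqn:expand}
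\Tr(\rho_jN)+\|G_j^{1/2}N\rho_j^{1/2}\|_2^2+O(\|N\|^3).
\end{equation}
Let $s=\rho_1-\rho_2$ and $\sigma=\rho_3$.

\noindent
{\bf 2.} Claim: $\beta(s)\geq d/2$.

The extreme eigenvalues of $E$ differ by more than $\ep/2$. Let $\Pi$ be the
spectral projection of $E$ above their midpoint. Then
$z_1-E\geq(\ep/4)(I-\Pi)$ and $z_2+E\geq(\ep/4)\Pi$. By \eqref{eqn:rho},
$$
\Tr(\rho_j(z_j-X_j))=(\delta_j^2/d)\Tr G_j\leq\ep/16\qquad(j=1,2).
$$
So $\Tr(\rho_1\Pi)\geq3/4$ and $\Tr(\rho_2\Pi)\leq1/4$, which gives
$\Tr s_+\geq1/2$. Since $\Tr s=0$, the eigenvalues of $s$ satisfy
$\sum_l(\nu_j-\nu_l)_+\geq d(\nu_j)_+$. Summing over $j$ proves the claim.

\noindent
{\bf 3.} The free indices.

Call $i$ {\em free} if $\|\Delta_i\|^2<\Lambda\ep$. For any other index we have
$\Lambda\ep P_i\leq\Delta_i^2$. So by \eqref{eqn:apriori},
\begin{equation}\label{eqn:free}
\sum_{i\ \mathrm{free}}c_iP_i\geq\Bigl(1-5\ep-\frac{5}{\lambda\Lambda}\Bigr)I
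\geq\Bigl(1-\frac{\kappa}{2}\Bigr)I .
\end{equation}
We will vary only the free $P_i$. In the rest of the proof, $i$ runs over the
free indices, and the notation $v_i,r_i,H,D,q_s,R$ of Section \ref{sec:index}
refers to this subfamily. The $v_i$ are chosen in $\bF^d$.

\noindent
{\bf 4.} Claim: \eqref{eqn:omega} holds with $\omega=12\sqrt{\lambda\ep}$.

The first variation of $\Phi$ in $P_i$ vanishes, so
$(I-P_i)(s+\lambda\sigma\Delta_i+\lambda\Delta_i\sigma)v_i=0$. That is,
$$
r_i=-\lambda(\sigma\Delta_iv_i+\xi_i),\qquad
\xi_i=(I-P_i)\Delta_i\sigma v_i-P_i\sigma\Delta_iv_i .
$$
We have
$$
|\xi_i|\leq2|\Delta_i\sigma v_i|
\leq2\,\Tr(\sigma\Delta_i^2)^{1/2}\,\Tr(\sigma P_i)^{1/2}.
$$
Let $m=\|M\|^{1/2}$. Since $\Tr\sigma=1$ and $\|\mu(P)\|\leq2$, the
Cauchy-Schwarz inequality gives $\sum c_i|\xi_i|\leq3m$.

Let $W$ and $V$ be the matrices with columns $\sqrt{c_i}\,\Delta_iv_i$ and
$\sqrt{c_i}\,v_i$. Then $WW^*\leq M$, so $\|\sigma W\|_1\leq m$. Also
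$\|V\|\leq\sqrt2$. Using $c_i\leq1$ and $\sum c_i\leq d$, we obtain
\begin{align*}
\|R\|_1&\leq\lambda(\|\sigma W\|_1+3m)\leq4\lambda m,\\
\Bigl\|\sum_ic_ir_iv_i^*\Bigr\|_1&\leq\lambda(\|\sigma WV^*\|_1+3m)\leq5\lambda m,\\
\sum_ic_i|r_i|&\leq\lambda(\sqrt d\,\|\sigma W\|_2+3m)\leq4d\lambda m .
\end{align*}
By \eqref{eqn:apriori}, $5\lambda m\leq5\sqrt{5\lambda\ep}\leq\omega$. This
proves the claim.

\noindent
{\bf 5.} The second variation.

Let $\eta^2=2^{-11}\kappa\ep$. By \eqref{eqn:free} and Claim 4, Proposition
\ref{thm:index} applies with $\zeta=\kappa/2$. It gives a family $(y^\alpha)$
defined over $\bF$. For each $\alpha$, move $P$ along the curve
\eqref{eqn:curve} with $y=y^\alpha$, keeping $z$ fixed. Let $\Theta$ be the sum
over $\alpha$ of the coefficients of $t^2$ in $\Phi$. By minimality,
$\Theta\geq0$. According to \eqref{eqn:expand}, $\Theta$ has three parts.

(i) The second order terms of $X_1$ and $X_2$ contribute
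$\sum_\alpha q_s(y^\alpha)$. By Proposition \ref{thm:index} and Claim 2, this is at
most
$$
d\,(-\kappa/4+2\omega+\omega/\eta).
$$

(ii) The second order term of $X_3$ contributes at most $3\lambda d$. To see
this, note that
$$
\Delta_i^2=P_i^0+(I-P_i^0)P_i(I-P_i^0)-P_i^0P_iP_i^0
$$
is affine in $P_i$. By \eqref{eqn:curve}, its coefficient of $t^2$ is at most
$$
(I-P_i^0)y_iy_i^*(I-P_i^0)+|y_i|^2P_i^0 .
$$
Since $(y^\alpha)$ has bound $1$, we have
$\sum_\alpha y_i^\alpha(y_i^\alpha)^*\leq I$ and
$\sum_\alpha|y_i^\alpha|^2\leq d$. So the contribution is at most
$\lambda\sum_ic_i(1+d\Tr(\sigma P_i^0))\leq3\lambda d$.

(iii) The first derivative of $X_j$ has the form $D_jy+(D_jy)^*$, where
$$
D_1=D,\qquad D_2=-D,\qquad
D_3y=\lambda\sum_ic_i(\Delta_iy_iv_i^*+y_iv_i^*\Delta_i).
$$
Suppose that $(D_jy^\alpha)_\alpha$ has bound $b_j$. In an eigenbasis of $X_j$,
each matrix entry of $D_jy^\alpha$ has squared modulus summing over $\alpha$ to at
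most $b_j$. So by \eqref{eqn:rho},
$$
\sum_\alpha\bigl\|G_j^{1/2}\bigl(D_jy^\alpha+(D_jy^\alpha)^*\bigr)\rho_j^{1/2}\bigr\|_2^2
\leq4b_j\Tr G_j\,\Tr\rho_j\leq4b_jd/\delta_j .
$$
We may take $b_1=b_2=\eta^2$. The $i$-th component of $D_3^*Z$ is
$\lambda c_i(I-P_i)(\Delta_iZ+Z\Delta_i)v_i$. Therefore
$$
|D_3^*Z|^2\leq2\lambda^2\sum_ic_i\bigl(\|\Delta_iZ\|_2^2+\|Z\Delta_i\|_2^2\bigr)
\leq4\lambda^2\|M\|\,\|Z\|_2^2 ,
$$
and we may take $b_3=20\lambda\ep$. The total contribution of the first
derivatives is at most $d\,(128\eta^2/\ep+80\lambda)$.

Adding (i), (ii) and (iii), we get
$$
0\leq\frac{\Theta}{d}\leq-\frac{\kappa}{4}+2\omega+\frac{\omega}{\eta}
+\frac{128\eta^2}{\ep}+83\lambda .
$$
But $128\eta^2/\ep=\kappa/16$, $\omega/\eta=3\kappa/64$, and
$2\omega+83\lambda<\kappa/16$. So the right hand side is negative, which is a
contradiction.
\end{proof}

\subsection{Operator norm and uniform bounds}

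\begin{thm}\label{thm:op}
Let $0<c_i\leq1-\kappa$ and $\sum c_i=d$. If $u_1,\ldots,u_n\in\bF^d$ satisfy
\eqref{eqn:nearly} with $0<\ep\leq1/2$, there is a Parseval frame
$v_1,\ldots,v_n\in\bF^d$ with $|v_i|^2=c_i$ such that
$$
\|U-V\|^2\leq C\kappa^{-3}\ep,\qquad
|u_i-v_i|^2\leq C\kappa^{-4}\ep\,c_i\quad(i=1,\ldots,n).
$$
\end{thm}
\begin{proof}
By Corollary \ref{thm:paulsen}, a Parseval frame with these norms exists. Any
such frame satisfies $\|U-V\|\leq3$ and $|u_i-v_i|\leq3\sqrt{c_i}$. This suffices
if $\ep>\kappa/80$, so we assume that $\ep\leq\kappa/80$.

Let $x_i^0=u_i/|u_i|$, and let $V_0$ have columns $\sqrt{c_i}\,x_i^0$. Then $V_0$
is $U$ times a diagonal matrix which is within $\ep$ of $I$. So
$\|U-V_0\|\leq2\ep$, and the $i$-th columns differ by at most $2\ep\sqrt{c_i}$.
By \eqref{eqn:nearly}, $\|V_0V_0^*-I\|\leq4\ep$.

If $x,x'$ are unit vectors with $x^*x'\geq0$, then
$|x-x'|^2\leq2\|xx^*-x'x'^*\|^2$, and hence
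$$
(x-x')(x-x')^*\leq2(xx^*-x'x'^*)^2 .
$$
We apply Proposition \ref{thm:ophalf} repeatedly, with $\ep_j=2^{2-j}\ep$ at step
$j\geq0$. At each step we represent the new projections by unit vectors
$x_i^{j+1}\in\bF^d$ with $(x_i^j)^*x_i^{j+1}\geq0$. The matrices $V_j$ with columns
$\sqrt{c_i}\,x_i^j$ satisfy
$$
\|V_jV_j^*-I\|\leq\ep_j,\qquad\|V_{j+1}-V_j\|^2\leq10\ep_j/\lambda,\qquad
|x_i^{j+1}-x_i^j|^2\leq2\Lambda\ep_j .
$$
Since $\sum_j\sqrt{\ep_j}\leq7\sqrt{\ep}$, they converge, and the limit $V$ has
the required properties.
\end{proof}

We end with examples which show that the exponents are optimal and that some
bound on the weights is necessary in Theorem \ref{thm:op}.

\begin{ex}
Let $A$ be the projection onto the first $d$ coordinates. For every
$B\in\cO(A)$ with diagonal $c$,
$$
\|A-B\|_2^2=2d-2\sum_{i\leq d}c_i=\|\diag A-c\|_1 .
$$
So Theorem \ref{thm:SH} is sharp for projections, up to the absolute constant.
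\end{ex}

\begin{ex}
Let $d=2$, $n=4$ and $c_i=1/2$. Let the $u_i$ have the prescribed norms and the
directions
$$
e_1,\qquad e_1,\qquad \sin\theta\,e_1+\cos\theta\,e_2,\qquad
-\sin\theta\,e_1+\cos\theta\,e_2,
$$
where $0<\theta\leq\pi/4$. Then \eqref{eqn:nearly} holds with $\ep=\sin^2\theta$.
An exact solution satisfies $P_1+P_2=2I-P_3-P_4$. Comparing eigenvalues, we see
that its first two lines make the same angle as its last two. For the $u_i$ these
angles are $0$ and $2\theta$, so some line must turn by at least $\theta/2$.
Hence the power of $\ep$ cannot be improved in either bound of Theorem
\ref{thm:op}.
\end{ex}

\begin{ex}
Let $n=d+1$ and $c_i=d/n$. Fix $2\leq m\leq d$, and let
$x=m^{-1/2}(e_1+\cdots+e_m)$. A Parseval frame $U$ with Gram matrix $I-xx^*$
satisfies \eqref{eqn:nearly} with $\ep=1/m$. An exact solution $V$ has Gram matrix
$I-yy^*$, where $|y_i|^2=1/n$. So
$$
\|U-V\|^2\geq|Vx|^2=1-|y^*x|^2\geq1-m/n .
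$$
Letting $n\to\infty$ with $m$ fixed, we see that no bound on $\|U-V\|$ which is
independent of $\kappa$ can tend to zero with $\ep$ uniformly in the dimension.
\end{ex}

\end{document}
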